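\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}

\def\R{{\mathbf R}}
\def\NN{{\mathbf N}}
\def\TT{{\mathcal T}}
\def\cc{{\mathfrak c}}
\def\pf{\noindent{\bf Proof. }}
\def\epf{\hfill $\blacksquare$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title[Lipschitz equivalence of uniformly convex spaces]
{Norm-preserving maps and Lipschitz equivalence of uniformly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two Lipschitz equivalent reflexive Banach spaces need not be
isomorphic. The examples are classical, uniformly convex and nonseparable:

\begin{Thm*}
Suppose $\aleph_1\leq\kappa\leq\cc$. Let $X=\ell_p(\ell_q(\kappa))$ with
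$1<q<p<\infty$, or let $X=L_p(\{0,1\}^\kappa)$ with $2<p<\infty$. Then $X$ is
Lipschitz equivalent to $\ell_p(\kappa;X)$, but no bounded linear operator from
$\ell_p(\kappa;X)$ to $X$ is injective.
\end{Thm*}

This contrasts with the theorem of Heinrich and Mankiewicz that Lipschitz
equivalent separable reflexive spaces embed in each other as complemented
subspaces. As an application we find the exact range of their rigidity theorem
for $\sigma$-finite $L_p$-spaces with $p>2$:

\begin{Thm*}
Suppose $2<p<\infty$ and $\mu$ is a $\sigma$-finite measure. Every Banach space
Lipschitz equivalent to $L_p(\mu)$ is isomorphic to it if and only if $L_p(\mu)$
is separable.
\end{Thm*}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two real Banach spaces are {\it Lipschitz equivalent} if there is a bijection
between them which is Lipschitz and has a Lipschitz inverse. By differentiating
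such a bijection, Heinrich and Mankiewicz \cite{HM} obtained the following.

\begin{Thm}[Heinrich-Mankiewicz]\label{HMThm}
Suppose $X$ is a separable reflexive Banach space and $Y$ is Lipschitz equivalent
to $X$. Then each of the two spaces is isomorphic to a complemented subspace of
the other. If $X$ is $\ell_p$ or $L_p[0,1]$, $1<p<\infty$, then $Y$ is isomorphic
to $X$.
\end{Thm}

This leads to the long-standing problem of whether Lipschitz equivalent reflexive
spaces, separable or not, must be isomorphic. See \cite{BL}, \cite{K1} and
\cite{GLZ} for the history of Lipschitz classification.

Without reflexivity the answer is negative. Aharoni and Lindenstrauss \cite{AL}
found a $C(K)$-space that is Lipschitz equivalent, but not isomorphic, to
$c_0(\cc)$. Further nonseparable pairs are due to Deville, Godefroy and Zizler
\cite{DGZ} and to Godefroy and Kalton \cite{GK}. All of them come from a linear
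quotient map that has a Lipschitz right inverse and no bounded linear one. That
method cannot give reflexive spaces. Indeed, the kernel of such a quotient map is a
Lipschitz retract, and a reflexive subspace that is a Lipschitz retract is
complemented \cite{L}. A separable pair was recently announced in \cite{O1}, and a
separable space $Z$ with no linear copy of $c_0$ that is Lipschitz equivalent to
$Z\oplus c_0$ in \cite{O2}. The latter space cannot be reflexive, and the abstract
of \cite{O1} makes no claim of reflexivity. To our knowledge no reflexive pair was
known.

We give uniformly convex pairs of density $\aleph_1$ (see \ref{Main}). One member
of each pair does not even embed linearly in the other, which by \ref{HMThm} cannot
happen for separable reflexive spaces. Both members can be taken to be
$L_p$-spaces.

Our starting point is an idea of Cencelj, Dydak, Smrekar and Vavpeti\v c
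\cite{CDSV}. In their study of the sublinear Higson corona they work with
{\it norm-preserving} maps $x\mapsto |x|\cdot f(x)$. They show that such a map is
Lipschitz exactly when the Lipschitz constant of $f$ on the annulus of radius about
$t$ is $O(1/t)$, and they construct partitions of unity that vary at this rate
(Propositions 2.2 and 3.2 of \cite{CDSV}). We apply this principle to uncountably
many norms at once.

Index the summands of an uncountable $\ell_p$-sum by branches of the binary tree,
and the summands of a countable one by its nodes. The coordinate that belongs to a
branch $\gamma$ will be moved to nodes of $\gamma$ at which it is larger than the
coordinates of all other branches. A linear map would have to choose those nodes in
advance, and there are too few of them. We choose them by a partition of unity that
depends on the norms of the coordinates and varies at a rate inversely proportional
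to the $\gamma$-th norm (Section 3). The move itself is norm-preserving on every
branch (Section 2). Hence the same partition of unity can be read off from the
image, and this is what makes the map invertible.

Three further ideas are borrowed. Aharoni and Lindenstrauss \cite{AL} already used
an almost disjoint family and gave priority to larger coordinates. Linear
isomorphisms that vary with the norm of the argument go back to Ribe \cite{R}.
Homogeneous cut-offs governed by the tails of a vector were used by Kalton
\cite{K2} to construct uniform homeomorphisms.

\section{Norm-preserving maps depending on a window}

Throughout, $\NN=\{0,1,2,\ldots\}$, $1<p<\infty$, $p^*=p/(p-1)$ and
$r=\max(p,p^*)$. We write $\ell_p(I;E)$ for the $\ell_p$-sum of copies of $E$
indexed by $I$, and $\ell_p(E)$ if $I$ is countably infinite. A map $f$ is
{\it homogeneous} if $f(\lambda w)=\lambda f(w)$ for all $\lambda\ge 0$.

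In Sections 2--4 we fix a Banach space $E$ and an isomorphism
$S\colon E\oplus E\to E$. The letter $C$ stands for constants that depend only on
$p$ and $S$. Put
$$F=\ell_p(\NN;E),\qquad W=E\oplus_p F.$$
An element $w=(x,y)$ of $W$ is also viewed as a sequence $(w_n)_{n\ge -1}$ with
$w_{-1}=x$, and $F$ is identified with the subspace $x=0$.

\begin{Def}\label{WindowDef}
A {\it window} is a pair $\sigma=(\xi,\theta)$ of sequences in $[0,1]$, indexed by
$\NN$, such that $\|\xi\|_r=1$ and $\theta_n=1$ whenever $\xi_n>0$. The distance
between two windows is
$$d(\sigma,\sigma')=\|\xi-\xi'\|_r+\|\theta-\theta'\|_\infty\leq 3.$$
We set $\theta_{-1}=1$ and write $\theta w=(\theta_nw_n)_{n\ge -1}$. The projection
of $W$ onto the coordinates $n$ with $\theta_n=1$ is denoted by $P_\sigma$.
\end{Def}

First we insert the extra coordinate $x$ into $F$ linearly, at the place indicated
by the window.

\begin{Prop}\label{Linear}
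There are $L\ge 2$ and isomorphisms $U_\sigma\colon W\to F$, one for each window,
with the following properties:
\begin{itemize}
\item[a.] $\|U_\sigma^{\pm1}\|\leq L$ and
$\|U_\sigma^{\pm1}-U_{\sigma'}^{\pm1}\|\leq L\, d(\sigma,\sigma')$.
\item[b.] $U_\sigma P_\sigma=P_\sigma U_\sigma$, and $U_\sigma w=w$ if
$P_\sigma w=0$.
\end{itemize}
\end{Prop}
\pf Define $J\colon E\to F$ and $Q\colon F\to E$ by
$$Je=(\xi_n^{r/p}e)_{n\ge 0},\qquad Qy=\sum_{n\ge 0}\xi_n^{r/p^*}y_n.$$
Both have norm at most $1$, and $QJ$ is the identity since $\sum\xi_n^r=1$. If
$s\in\{p,p^*\}$, then $\alpha=r/s\ge 1$, so the mean value theorem and H\"older's
inequality give
$$\|\xi^\alpha-(\xi')^\alpha\|_s\leq
\alpha\|\xi+\xi'\|_r^{\alpha-1}\|\xi-\xi'\|_r\leq\alpha 2^{\alpha-1}\|\xi-\xi'\|_r.$$
Thus $J$ and $Q$ are Lipschitz functions of $\xi$ in the operator norm. Put
$$U_\sigma(x,y)=y+J\big(S(x,Qy)-Qy\big).$$
Then $QU_\sigma(x,y)=S(x,Qy)$, and one checks directly that
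$$U_\sigma^{-1}v=\big(x,\;v+J(e-Qv)\big),\quad\text{where }(x,e)=S^{-1}Qv.$$
These formulas give a). Part b) holds because $J$ and $Q$ involve only coordinates
with $\xi_n>0$, and $\theta_n=1$ for those.
\epf

Next we make $U_\sigma$ norm-preserving. Multiplying the whole vector by a scalar
would disturb coordinates outside of the window, so the rescaling has to fade out
together with $\theta$.

\begin{Prop}\label{NormPres}
There are homogeneous bijections $T_\sigma\colon W\to F$, one for each window, with
the following properties:
\begin{itemize}
\item[a.] $\|T_\sigma w\|=\|w\|$ for all $w\in W$.
\item[b.] $(T_\sigma w)_n=w_n$ if $\theta_n=0$.
\item[c.] $\|T_\sigma w-T_{\sigma'}w'\|\leq
C\big(\|w-w'\|+\|w\|\, d(\sigma,\sigma')\big)$, and the same inequality holds for
the inverse maps.
\end{itemize}
\end{Prop}
\pf For $t\in\R$ let $D^\theta_t$ multiply the $n$-th coordinate by
$\exp(t\theta_n^p)$. These operators form a one-parameter group, and they commute
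with $U_\sigma$ by \ref{Linear}b). Given $w\in W$, put $u=U_\sigma w$. By
\ref{Linear}, the vectors $u$ and $w$ agree in all coordinates with $\theta_n<1$, and
\begin{equation}\label{Compare}
L^{-1}\|P_\sigma w\|\leq\|P_\sigma u\|\leq L\|P_\sigma w\|,\qquad
L^{-1}\|\theta w\|\leq\|\theta u\|\leq L\|\theta w\|.
\end{equation}
Consider the function
$$g(t)=\|D^\theta_tu\|^p-\|w\|^p.$$
If $\theta w=0$, then $D^\theta_tu=u=w$ and $g$ vanishes identically; put $\tau=0$.
Otherwise $g$ is strictly increasing, and \eqref{Compare} gives
$g(-\log L)\leq 0\leq g(\log L)$. In that case let $\tau\in[-\log L,\log L]$ be the
unique zero of $g$. Define
$$T_\sigma w=D^\theta_\tau U_\sigma w.$$
This map is homogeneous and satisfies a) and b).

The same recipe with $U_\sigma^{-1}$ in place of $U_\sigma$ defines a map $F\to W$.
If $v=D^\theta_\tau U_\sigma w$ and $\|v\|=\|w\|$, then
$D^\theta_{-\tau}U_\sigma^{-1}v=w$ has the same norm as $v$. By uniqueness the
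second map sends $v$ to $w$. By symmetry the two maps are mutually inverse, and it
suffices to prove c) for $T_\sigma$.

Let $u'$, $\tilde g$ and $\tau'$ be the objects associated with $w'$ and $\sigma'$.
Put $d=d(\sigma,\sigma')$ and
$$\varepsilon=\|w-w'\|+(\|w\|+\|w'\|)\,d\leq 4\|w-w'\|+2\|w\|\,d.$$
By \ref{Linear}a),
\begin{equation}\label{Close}
\|u-u'\|\leq L\varepsilon,\qquad \|\theta u-\theta'u'\|\leq 2L\varepsilon,\qquad
\|\theta w-\theta'w'\|\leq\varepsilon.
\end{equation}
We will show $\|T_\sigma w-T_{\sigma'}w'\|\leq C\varepsilon$. As $\varepsilon$ is
symmetric, we may assume $m:=\|\theta w\|\ge\|\theta'w'\|$. If $m=0$, then
$T_\sigma w=u$ and $T_{\sigma'}w'=u'$, and we are done. So assume $m>0$.

Since $\|u\|^p-\|w\|^p=\|\theta u\|^p-\|\theta w\|^p$, we can write
$$g(t)=\sum_n k_t(\theta_n)\|\theta_nu_n\|^p-\|\theta w\|^p,\qquad
k_t(s)=1+\frac{\exp(pts^p)-1}{s^p},$$
with $k_t(0)=1+pt$. The functions $k_t$ are bounded and Lipschitz on $[0,1]$,
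uniformly for $|t|\leq\log L$. For $v,v'\in W$, H\"older's inequality gives
$$\sum_n\big|\,\|v_n\|^p-\|v'_n\|^p\big|\leq p(\|v\|+\|v'\|)^{p-1}\|v-v'\|.$$
Apply it to the pairs $(\theta u,\theta'u')$ and $(\theta w,\theta'w')$. All four
vectors have norm at most $Lm$. Using \eqref{Close} and
$md\leq\|w\|d\leq\varepsilon$, we get
$$|g(t)-\tilde g(t)|\leq Cm^{p-1}\varepsilon+Cm^pd\leq Cm^{p-1}\varepsilon
\quad\text{for }|t|\leq\log L.$$
On the same interval
$$\frac{dg}{dt}=p\sum_n\exp(pt\theta_n^p)\|\theta_nu_n\|^p\ge pL^{-2p}m^p.$$
As $g(\tau)=\tilde g(\tau')=0$, it follows that
$pL^{-2p}m^p|\tau-\tau'|\leq|g(\tau')-\tilde g(\tau')|$, so
$m|\tau-\tau'|\leq C\varepsilon$. Finally, $\theta_n^p\leq\theta_n$, and therefore
\begin{align*}
\|T_\sigma w-T_{\sigma'}w'\|
&\leq\|(D^\theta_\tau-D^\theta_{\tau'})u\|+\|(D^\theta_{\tau'}-D^{\theta'}_{\tau'})u\|
+\|D^{\theta'}_{\tau'}(u-u')\|\\
&\leq L|\tau-\tau'|\,\|\theta u\|+Cd\,\|u\|+L\|u-u'\|\leq C\varepsilon.
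\end{align*}
\epf

\section{The binary tree and partitions of unity}

Fix a set $\Gamma\subset\{0,1\}^\NN$, and let $\TT$ be the countable set of finite
binary words, including the empty one. The initial segment of $\gamma\in\Gamma$ of
length $n$ is denoted by $\gamma|n$. The sets
$$\Gamma_n(\gamma)=\{\delta\in\Gamma\setminus\{\gamma\}\ :\ \delta|n=\gamma|n\}$$
decrease from $\Gamma_0(\gamma)=\Gamma\setminus\{\gamma\}$ and have empty
intersection. Let $\psi\colon[0,\infty)\to[0,1]$ be equal to $1$ on $[0,1/4]$, equal
to $0$ on $[1/2,\infty)$, and affine in between. It is $4$-Lipschitz.

Suppose $a\in\ell_p(\Gamma)$ is nonnegative and $a_\gamma>0$. We measure the other
branches against $\gamma$ by
$$c_\delta=(a_\delta/a_\gamma)^2\quad(\delta\ne\gamma).$$
Since $r\ge p$, the family $c$ is $r$-summable. Put $b_0=1$ and
$$\rho_n=\big\|c|_{\Gamma_n(\gamma)}\big\|_r\quad(n\ge 0),\qquad
b_n=\big\|c|_{\Gamma_{n-1}(\gamma)\setminus\Gamma_n(\gamma)}\big\|_r\quad(n\ge 1).$$
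Thus $\rho_n^r=\sum_{k>n}b_k^r$ decreases to $0$. Define
$$\eta_n=\min(b_n,1)\,\psi(\rho_n),\qquad \xi=\eta/\|\eta\|_r,\qquad
\theta_n=\psi(\rho_n/2),\qquad \sigma_\gamma(a)=(\xi,\theta).$$
The numbers $\xi_n^r$ form the partition of unity mentioned in the Introduction.

\begin{Prop}\label{Basic}
Suppose $a\in\ell_p(\Gamma)$ is nonnegative.
\begin{itemize}
\item[a.] If $a_\gamma>0$, then $\|\eta\|_r\ge 1/4$ and $\sigma_\gamma(a)$ is a
window.
\item[b.] $\sigma_\gamma(\lambda a)=\sigma_\gamma(a)$ for $\lambda>0$, and
$\sigma_\gamma$ is continuous on the set where $a_\gamma>0$.
\item[c.] For each word $\nu$ of length $n$ there is at most one $\gamma$ such that
$\gamma|n=\nu$, $a_\gamma>0$, and the window $\sigma_\gamma(a)$ has $\theta_n>0$.
\end{itemize}
\end{Prop}
\pf a). Let $k$ be the first index with $\rho_k\leq 1/4$. Then $\eta_n=\min(b_n,1)$
for $n\ge k$. If $k=0$, then $\eta_0=1$. Otherwise
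$\sum_{n\ge k}b_n^r=\rho_{k-1}^r>4^{-r}$. In both cases $\|\eta\|_r\ge 1/4$. If
$\xi_n>0$, then $\rho_n<1/2$, so $\theta_n=1$.

b). The family $c$ does not change under scaling, and it depends continuously on $a$
in the $\ell_r$-norm. Both $\|b-b'\|_r$ and $\|\rho-\rho'\|_\infty$ are at most
$\|c-c'\|_r$, and
$\|\eta-\eta'\|_r\leq\|b-b'\|_r+4\|b\|_r\|\rho-\rho'\|_\infty$. Now use a).

c). If $\theta_n>0$, then $\rho_n<1$, so $a_\delta<a_\gamma$ for all
$\delta\in\Gamma_n(\gamma)$. This cannot hold for two branches through $\nu$.
\epf

For $a_\gamma>0$ let $N(\gamma)$ be the first $n$ with $\rho_n\leq 4$, and put
$R(\gamma)=\Gamma_{N(\gamma)}(\gamma)$. We will see that, apart from $a_\gamma$,
only the coordinates in $R(\gamma)$ influence $\sigma_\gamma$ near $a$. A single
coordinate may influence many windows, but only boundedly many in each dyadic
annulus of values of $a_\gamma$.

\begin{Prop}\label{Annuli}
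Suppose $a\in\ell_p(\Gamma)$ is nonnegative. For every $\delta\in\Gamma$,
$$\sum_{\gamma\,:\,a_\gamma>0,\ \delta\in R(\gamma)}(a_\delta/a_\gamma)^p\leq C.$$
\end{Prop}
\pf We may assume $a_\delta>0$. If $\delta\in R(\gamma)$, then
$(a_\delta/a_\gamma)^2\leq 4$. So every $\gamma$ in the sum lies in one of the sets
$$A_j=\{\gamma\ :\ \delta\in R(\gamma),\ 2^{j-1}a_\delta\leq a_\gamma<2^ja_\delta\},
\qquad j\ge 0.$$
If $A_j\ne\emptyset$, choose $\gamma\in A_j$ with the smallest $N=N(\gamma)$. Any
other $\beta\in A_j$ agrees with $\delta$ up to length $N(\beta)\ge N$. Hence
$\beta|N=\delta|N=\gamma|N$, that is, $\beta\in R(\gamma)$. Moreover
$(a_\beta/a_\gamma)^2>1/4$. Therefore $(|A_j|-1)4^{-r}\leq\rho_N^r\leq 4^r$, and the
sum is at most $(1+16^r)\sum_{j\ge 0}2^{-(j-1)p}$.
\epf

The next result is our counterpart of the condition in Proposition 2.2 of
\cite{CDSV}. It says that $\sigma_\gamma$ varies at the rate $1/a_\gamma$,
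simultaneously for all $\gamma$.

\begin{Prop}\label{Rate}
Suppose $A\subset\Gamma$ is finite and $a\ge 0$ is supported in $A$. If $a'\ge 0$ is
supported in $A$ and is sufficiently close to $a$, then
$$\Big(\sum_{\gamma\,:\,a_\gamma>0}a_\gamma^p\,
d\big(\sigma_\gamma(a),\sigma_\gamma(a')\big)^p\Big)^{1/p}\leq C\|a-a'\|_p,$$
where $C$ does not depend on $A$ or $a$.
\end{Prop}
\pf Fix $\gamma$ with $a_\gamma>0$, and mark by primes the quantities associated
with $a'$. Let $N=N(\gamma)$ and $R(\gamma)$ be computed from $a$, and put
$$\Delta_\gamma=\big\|(c-c')|_{R(\gamma)}\big\|_r.$$
Then $|\rho_n-\rho'_n|\leq\Delta_\gamma$ for $n\ge N$, and
$\sum_{n>N}|b_n-b'_n|^r\leq\Delta_\gamma^r$. We compare the two windows in three
ranges.

If $n<N$, then $\rho_n>4$. So $\rho'_n>1$ for $a'$ close to $a$, and
$\eta_n,\eta'_n,\theta_n,\theta'_n$ all vanish.

If $n>N$, then $|\eta_n-\eta'_n|\leq|b_n-b'_n|+4\Delta_\gamma b_n$. The
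$\ell_r$-norm of these differences is at most
$\Delta_\gamma+4\Delta_\gamma\rho_N\leq 17\Delta_\gamma$.

Let $n=N$. Either $N=0$, or $b_N^r+\rho_N^r=\rho_{N-1}^r>4^r$, in which case $b_N>2$
or $\rho_N>2$. If $N=0$ or $b_N>2$, then $\min(b_N,1)=\min(b'_N,1)=1$ for $a'$ close
to $a$, and $|\eta_N-\eta'_N|\leq 4\Delta_\gamma$. If $\rho_N>2$, then
$\eta_N=\eta'_N=0$ for $a'$ close to $a$.

Thus $\|\eta-\eta'\|_r\leq 21\Delta_\gamma$ and
$\|\theta-\theta'\|_\infty\leq 2\Delta_\gamma$. Since
$\|\xi-\xi'\|_r\leq 2\|\eta-\eta'\|_r/\|\eta\|_r$, \ref{Basic}a) gives
\begin{equation}\label{DDelta}
d\big(\sigma_\gamma(a),\sigma_\gamma(a')\big)\leq 170\,\Delta_\gamma.
\end{equation}

Put $h=a'-a$. As $h\to 0$ in the finite-dimensional space $\R^A$,
$$c'_\delta-c_\delta=\frac{2a_\delta h_\delta}{a_\gamma^2}
-\frac{2c_\delta h_\gamma}{a_\gamma}+O(\|h\|_p^2),$$
where the implied constant may depend on $a$ and $A$. Using $\rho_N\leq 4$ and
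$\|\cdot\|_r\leq\|\cdot\|_p$, we obtain
$$a_\gamma\Delta_\gamma\leq
2\Big(\sum_{\delta\in R(\gamma)}(a_\delta/a_\gamma)^p|h_\delta|^p\Big)^{1/p}
+8|h_\gamma|+O(\|h\|_p^2).$$
Take the $\ell_p$-norm over the finitely many $\gamma$ with $a_\gamma>0$ and
interchange the two summations. By \ref{Annuli} the result is at most
$C\|h\|_p+O(\|h\|_p^2)$. For small $h$ the last term is at most $\|h\|_p$, and
\eqref{DDelta} completes the proof.
\epf

\section{Absorption of uncountable sums}

We write elements of $\ell_p(\Gamma;F)$ as $u=(u_{\gamma,n})$ with
$u_{\gamma,n}\in E$. Elements of $\ell_p(\Gamma;W)$ are written as $z=(x,y)$ with
$x\in\ell_p(\Gamma;E)$ and $y\in\ell_p(\Gamma;F)$.

\begin{Def}\label{SparseDef}
An element $u\in\ell_p(\Gamma;F)$ is {\it $k$-sparse} if for each word $\nu$, of
length $n$ say, there are at most $k$ branches $\gamma$ with $\gamma|n=\nu$ and
$u_{\gamma,n}\ne 0$.
\end{Def}

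\begin{Prop}\label{Sparse}
There is a homogeneous bi-Lipschitz bijection
$\Phi\colon\ell_p(\Gamma;W)\to\ell_p(\Gamma;F)$ such that $\Phi(x,y)-y$ is
$1$-sparse for all $(x,y)$.
\end{Prop}
\pf Given $z\in\ell_p(\Gamma;W)$, put $a_\gamma=\|z_\gamma\|$ and define
$$\Phi(z)_\gamma=T_{\sigma_\gamma(a)}z_\gamma\quad\text{if }a_\gamma>0,\qquad
\Phi(z)_\gamma=0\quad\text{if }a_\gamma=0.$$
By \ref{NormPres}a), $\|\Phi(z)_\gamma\|=a_\gamma$. So $z$ and $\Phi(z)$ determine
the same $a$, and hence the same windows. Consequently $\Phi$ is a bijection, and
$\Phi^{-1}$ is given by the same formula with $T_\sigma^{-1}$ in place of
$T_\sigma$. Homogeneity follows from \ref{Basic}b). Sparseness follows from
\ref{NormPres}b) and \ref{Basic}c).

Let us show that $\Phi$ is Lipschitz. Suppose first that $z$ and $z'$ are supported
in a finite set $A\subset\Gamma$. Clearly $\|a-a'\|_p\leq\|z-z'\|$. If $a_\gamma=0$,
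then $\|\Phi(z)_\gamma-\Phi(z')_\gamma\|=\|z_\gamma-z'_\gamma\|$. If $a_\gamma>0$
and $z'$ is close to $z$, then $a'_\gamma>0$, and \ref{NormPres}c) gives
$$\|\Phi(z)_\gamma-\Phi(z')_\gamma\|\leq C\Big(\|z_\gamma-z'_\gamma\|
+a_\gamma\, d\big(\sigma_\gamma(a),\sigma_\gamma(a')\big)\Big).$$
By \ref{Rate}, every $z\in\ell_p(A;W)$ therefore has a neighborhood in
$\ell_p(A;W)$ whose points $z'$ satisfy
\begin{equation}\label{PhiLip}
\|\Phi(z)-\Phi(z')\|\leq C\|z-z'\|,
\end{equation}
with $C$ independent of $z$ and $A$. A map with this property is continuous, and its
upper Dini derivatives along any unit speed segment are at most $C$. So
\eqref{PhiLip} holds for all $z,z'\in\ell_p(A;W)$.

For arbitrary $z$ and $z'$, restrict both to an increasing sequence of finite sets
that exhausts their supports. By \ref{Basic}b) and \ref{NormPres}c), the images of
the restrictions converge to $\Phi(z)$ and $\Phi(z')$ in each coordinate $\gamma$.
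Fatou's lemma gives \eqref{PhiLip} in general. The same proof applies to
$\Phi^{-1}$.
\epf

The domain and the range of $\Phi$ are of course isomorphic. What matters is that
$\Phi$ changes only one entry at each node. This allows us to replace the
$\ell_p$-norm at each node by a larger one.

\begin{Thm}\label{Absorb}
Suppose $1<p<\infty$, $\Gamma$ is a set of cardinality at most $\cc$, and $E$ is a
Banach space isomorphic to $E\oplus E$. Suppose $G$ is a Banach space, and there are
a constant $K$ and operators $i_\gamma\colon E\to G$, $\pi_\gamma\colon G\to E$,
$\gamma\in\Gamma$, such that:
\begin{itemize}
\item[a.] $\pi_\gamma i_\gamma$ is the identity, and $\pi_\gamma i_\delta=0$ for
$\gamma\ne\delta$.
\item[b.] $\|i_\gamma\|\leq K$ for all $\gamma$.
\item[c.] $\big(\sum_\gamma\|\pi_\gamma g\|^p\big)^{1/p}\leq K\|g\|$ for all
$g\in G$.
\end{itemize}
Then there is a homogeneous bi-Lipschitz bijection from
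$\ell_p(\Gamma;E)\oplus\ell_p(G)$ onto $\ell_p(G)$.
\end{Thm}
\pf We may assume $\Gamma\subset\{0,1\}^\NN$, and we realize $\ell_p(G)$ as
$Y=\ell_p(\TT;G)$. Define a linear operator $\Pi\colon Y\to\ell_p(\Gamma;F)$ by
$$(\Pi y)_{\gamma,n}=\pi_\gamma y_{\gamma|n}.$$
By c), $\|\Pi\|\leq K$. If $u\in\ell_p(\Gamma;F)$ is $k$-sparse for some $k$, define
$\Lambda u$ by the finite sums
$$(\Lambda u)_\nu=\sum_{\gamma\,:\,\gamma|n=\nu}i_\gamma u_{\gamma,n},\qquad
n\text{ being the length of }\nu.$$
The map $\Lambda$ is linear on the space of all such $u$. By b),
$\|\Lambda u\|\leq kK\|u\|$, and by a), $\Pi\Lambda u=u$.

With $\Phi$ as in \ref{Sparse}, put
$$\Psi(x,y)=y+\Lambda\big(\Phi(x,\Pi y)-\Pi y\big),\qquad
x\in\ell_p(\Gamma;E),\ y\in Y.$$
The argument of $\Lambda$ is $1$-sparse and is a Lipschitz function of $(x,y)$. The
difference of two $1$-sparse elements is $2$-sparse, and $\|\Lambda u\|\leq 2K\|u\|$
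for those. Hence $\Psi$ is Lipschitz. It is also homogeneous.

In the opposite direction, for $v\in Y$ put
$$\Theta(v)=\big(x,\;v+\Lambda(u-\Pi v)\big),\quad
\text{where }(x,u)=\Phi^{-1}(\Pi v).$$
Here $u-\Pi v=u-\Phi(x,u)$ is $1$-sparse, so $\Theta$ is well defined and is
Lipschitz for the same reason as $\Psi$.

If $v=\Psi(x,y)$, then $\Pi v=\Phi(x,\Pi y)$, so
$\Theta(v)=(x,v+\Lambda(\Pi y-\Pi v))=(x,y)$. If $(x,y)=\Theta(v)$, then $\Pi y=u$,
so $\Psi(x,y)=y+\Lambda(\Pi v-u)=v$. Thus $\Theta=\Psi^{-1}$.
\epf

\section{Lipschitz structure of nonseparable $L_p$-spaces}

The linear obstruction is well known (compare \cite{ER}). It rests on Pitt's
theorem: every bounded operator from $\ell_p$ to $\ell_q$, $1\leq q<p<\infty$, is
compact (\cite{LT}, Proposition 2.c.3).

\begin{Prop}\label{NoInjection}
Suppose $\kappa$ is uncountable. Let $X=\ell_p(\ell_q(I))$, where
$1\leq q<p<\infty$ and $I$ is any set, or let $X=L_p(\mu)$, where $2<p<\infty$ and
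$\mu$ is $\sigma$-finite. Then no bounded operator $\ell_p(\kappa)\to X$ is
injective.
\end{Prop}
\pf Let $B\colon\ell_p(\kappa)\to\ell_q(I)$ be a bounded operator, $q<p$. Any
sequence of distinct unit basis vectors $e_\gamma$ is weakly null and spans a copy
of $\ell_p$, whose image is supported in a countable subset of $I$. By Pitt's
theorem the images of these vectors tend to $0$ in norm. So $Be_\gamma\ne 0$ for
only countably many $\gamma$. Applying this to each of the countably many summands
of $\ell_p(\ell_q(I))$ settles the first case.

In the second case we may assume that $\mu$ is finite, by a change of density. Then
$L_p(\mu)$ injects continuously into the Hilbert space $L_2(\mu)$, and the above
applies with $q=2$.
\epf

\begin{Thm}\label{Main}
Suppose $\aleph_1\leq\kappa\leq\cc$ and $X$ is one of the following uniformly convex
spaces:
\begin{itemize}
\item[a.] $X=\ell_p(\ell_q(\kappa))$, where $1<q<p<\infty$.
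\item[b.] $X=L_p(\{0,1\}^\kappa)$, where $2<p<\infty$.
\end{itemize}
Then there is a homogeneous bi-Lipschitz bijection between $X$ and the uniformly
convex space $\ell_p(\kappa;X)$, but no bounded linear operator from
$\ell_p(\kappa;X)$ to $X$ is injective. In particular, the two spaces are Lipschitz
equivalent and not isomorphic.
\end{Thm}
\pf The space $\ell_p(\kappa;X)$ contains $\ell_p(\kappa)$, so the statement about
operators follows from \ref{NoInjection}. To get the bijection we apply
\ref{Absorb} with a set $\Gamma$ of cardinality $\kappa$.

a). Take $E=\ell_q(\kappa)$ and $G=\ell_q(\Gamma;E)$, with the coordinate inclusions
and projections. Since $q<p$, the assumptions of \ref{Absorb} hold with $K=1$. The
space $G$ is isometric to $\ell_q(\kappa)$. So $\ell_p(G)$ is isometric to $X$, and
$\ell_p(\Gamma;E)\oplus\ell_p(G)$ is isomorphic to $\ell_p(\kappa;X)$.

b). Let $\Omega=\{0,1\}^\kappa$, with the usual product probability measure. Fix a
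sequence of distinct coordinates, and split $\Omega$ according to the first of them
that equals $1$. This shows that $X$ is isometric to $\ell_p(X)$. Hence $X$ is
isomorphic to $X\oplus X$ and to $X\oplus\R$, and so to each of its closed
hyperplanes. Let $E\subset X$ be the hyperplane of functions with mean zero. Then
$E$ is isomorphic to $X$ and to $E\oplus E$.

Let $G=L_p(\Omega^\Gamma)$, which is isometric to $X$. For $f\in E$ and $g\in G$ put
$$(i_\gamma f)(\omega)=f(\omega_\gamma),\qquad
\pi_\gamma g={\mathbf E}(g\mid\omega_\gamma)-{\mathbf E}g,$$
where $\pi_\gamma g$ is regarded as a function on $\Omega$. Each $i_\gamma$ is an
isometry, and \ref{Absorb}a) holds by independence. For $g\in L_2(\Omega^\Gamma)$
the functions $i_\gamma\pi_\gamma g$ are the projections of $g$ onto mutually
orthogonal subspaces, so $\sum_\gamma\|\pi_\gamma g\|_2^2\leq\|g\|_2^2$. For bounded
$g$ we have $\sup_\gamma\|\pi_\gamma g\|_\infty\leq 2\|g\|_\infty$. The Riesz-Thorin
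theorem, applied to finitely many $\gamma$ at a time, gives \ref{Absorb}c) with
$K=2$. Again $\ell_p(G)$ is isometric to $X$, and $\ell_p(\Gamma;E)\oplus\ell_p(G)$
is isomorphic to $\ell_p(\kappa;X)$.
\epf

In case b) the space $\ell_p(\kappa;X)$ is $L_p$ of a disjoint union of $\kappa$
copies of $\Omega$. So for $p>2$ an $L_p$-space over a probability measure can be
Lipschitz equivalent to an $L_p$-space that does not embed linearly in $L_p$ of any
$\sigma$-finite measure.

\begin{Cor}\label{SigmaFinite}
Suppose $2<p<\infty$ and $\mu$ is a $\sigma$-finite measure. The following
conditions are equivalent:
\begin{itemize}
\item[a.] $L_p(\mu)$ is separable.
\item[b.] Every Banach space Lipschitz equivalent to $L_p(\mu)$ is isomorphic to it.
\end{itemize}
\end{Cor}
\pf a)$\implies$b). A separable infinite-dimensional $L_p(\mu)$ is isomorphic to
$\ell_p$ or to $L_p[0,1]$, so \ref{HMThm} applies. The finite-dimensional case is
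clear.

b)$\implies$a). Suppose $L_p(\mu)$ is not separable. By Maharam's theorem \cite{M}
it is isometric to an $\ell_p$-sum of countably many spaces, each of which is $\R$
or $L_p(\{0,1\}^\lambda)$ for an infinite cardinal $\lambda$. Some $\lambda$ must be
uncountable. A conditional expectation then shows that $L_p(\mu)$ is isomorphic to
$X\oplus V$ for some $V$, where $X=L_p(\{0,1\}^{\aleph_1})$. By \ref{Main},
$L_p(\mu)$ is Lipschitz equivalent to $\ell_p(\aleph_1;X)\oplus V$. That space
contains $\ell_p(\aleph_1)$, so by \ref{NoInjection} it is not isomorphic to
$L_p(\mu)$.
\epf

\begin{Cor}\label{Hilbert}
Suppose $1<q<2$. The uniformly convex space $\ell_2(\ell_q(\aleph_1))$ has a
Lipschitz retract that is bi-Lipschitz homeomorphic to the Hilbert space
$\ell_2(\aleph_1)$, although it has no subspace isomorphic to $\ell_2(\aleph_1)$.
\end{Cor}
\pf The space $\ell_2(\aleph_1;X)$ has a complemented copy of $\ell_2(\aleph_1)$ for
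every $X\ne 0$. Use \ref{Main}a) with $p=2$, and \ref{NoInjection}.
\epf

\section{Final comments}

Since our bijections are homogeneous, they can be made norm-preserving in the sense
of \cite{CDSV}.

\begin{Prop}\label{Spheres}
Suppose $X$ is as in \ref{Main}. There is a norm-preserving bi-Lipschitz bijection
from $X$ onto $\ell_p(\kappa;X)$. In particular, the unit balls of the two spaces
are bi-Lipschitz homeomorphic, and so are their unit spheres.
\end{Prop}
\pf Let $\Psi$ be a homogeneous bijection such that $\Psi$ and $\Psi^{-1}$ are
$M$-Lipschitz. For $x\ne 0$ put $f(x)=\Psi(x)/\|\Psi(x)\|$. Then
$$\|f(x)-f(x')\|\leq\frac{2\|\Psi(x)-\Psi(x')\|}{\|\Psi(x)\|}
\leq\frac{2M^2\|x-x'\|}{\|x\|},$$
so $x\mapsto\|x\|\cdot f(x)$ is $(2M^2+1)$-Lipschitz. By homogeneity, its inverse is
obtained from $\Psi^{-1}$ in the same way.
\epf

Two questions are not answered by our construction. The first is whether Lipschitz
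equivalent {\it separable} reflexive spaces must be isomorphic. By \ref{HMThm}, a
counterexample could not be detected by the absence of a linear embedding, as ours
are. The second is whether \ref{SigmaFinite} holds for $1<p<2$. The linear
obstruction is still there, since $\ell_p(\aleph_1)$ does not embed in $L_p$ of a
finite measure \cite{ER}. However, the operators used in the proof of \ref{Main}b)
fail condition c) of \ref{Absorb} when $p<2$.

\end{document}
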